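# Approximately Counting the Solutions of 0-1 Integer Programs with a Nearly Linear Exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the set of solutions $x\in\{0,1\}^n$ of $m$ linear equations $Ax=b$ whose coefficients are integers of magnitude at most $\Delta$. Dynamic programming counts these solutions in $(n\Delta)^{O(m)}$ time. This is $2^{\Theta(m^2)}$ already when the coefficients are bounded and $n=2^{\Theta(m)}$. The Exponential Time Hypothesis only excludes running time $2^{o(m\log m)}$ (Knop, Pilipczuk, and Wrochna 2020).

For approximate counting and sampling, we close this gap up to one logarithmic factor in the exponent:

- The solutions can be counted within a factor $1\pm\varepsilon$, and sampled almost uniformly, in $2^{O(m\log^2m)}\Delta^{O(m)}$ time, multiplied by a polynomial in $1/\varepsilon$ and the input length. The same holds with arbitrary product weights.

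The algorithm has two main components:

1. A lower bound on the point probabilities of a sum of independent random vectors. It applies far outside the Gaussian regime, and its hypotheses lose only a polynomial in the dimension.
2. A search tree that turns each violation of these hypotheses into an additional equation. A binary-counter schedule for setting variables aside keeps the tree small.

## 1 Introduction

We are given a matrix $A\in\mathbb Z^{m\times n}$ with entries in $[-\Delta,\Delta]$, a target $b\in\mathbb Z^m$, and a vector $c\in\mathbb Q^n$ written in binary. We assume $m,\Delta\ge2$. A *solution* is an $x\in\{0,1\}^n$ with $Ax=b$, and its *weight* is $e^{c\cdot x}$. We want to estimate the total weight

$$Z=\sum_{x\in\{0,1\}^n:\ Ax=b}e^{c\cdot x},$$

and to sample from the distribution $\pi(x)=e^{c\cdot x}/Z$. For $c=0$ these tasks are counting and uniform sampling. For very large $c$ they become optimization. They also arise in statistics: conditional tests for logistic regression sample binary vectors with prescribed linear statistics [DS98].

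Much is known about optimization. Jin [Jin24] and Bringmann [Bri24] solved 0-1 Knapsack in $\tilde O(n+\Delta^2)$ time, and Jin asked whether such techniques extend to low-dimensional integer programs. For $m$ equations, Eisenbrand and Weismantel [EW20] gave running time $n(m\Delta)^{O(m^2)}$. Chen, Mao, and Zhang [CMZ26b] recently reduced the dependence on $\Delta$ to $\Delta^{2m+\delta}$ for fixed $m$ and $\delta>0$, with an unspecified dependence on $m$. Rohwedder and Węgrzycki [RW25] asked whether $2^{O(m^{2-\delta})}\mathrm{poly}(n)$ time is possible for 0/1 coefficients.

These algorithms start from *proximity*: some optimal solution is close to an optimum of the linear relaxation. Counting has no such starting point, since the solutions that matter can be far from each other. The dynamic program over all partial sums takes $(n\Delta)^{O(m)}$ time, and we know of no general counting algorithm that is substantially faster for large $n$.

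> *Main question: Can the solutions be approximately counted, and sampled, with an exponent nearly linear in $m$?*

### 1.1 Our contribution

We show that they can. Throughout, $T$ denotes a bound of the form

$$T=2^{O(m\log^2m)}\cdot\Delta^{O(m)}\cdot\mathrm{poly}(\text{input length}).$$

**Theorem 1.1.** *Whether $Z>0$ can be decided deterministically in time $T$. If $Z>0$, then for every $\varepsilon\in(0,1/2)$:*

1. *A randomized algorithm samples from a distribution within total variation distance $\varepsilon$ of $\pi$ in time $T\cdot\mathrm{polylog}(1/\varepsilon)$.*
2. *A randomized algorithm computes $\ln Z$ within $\pm\varepsilon$, with probability at least $3/4$, in time $T\cdot\mathrm{poly}(1/\varepsilon)$.*

The exponent is nearly optimal. Under the Exponential Time Hypothesis, one cannot decide in $2^{o(m\log m)}$ time whether $Ax=b$ has a nonnegative integer solution, even for a 0/1 matrix with $n,\|b\|_\infty=O(m\log m)$ [KPW20]. Copying each column $\|b\|_\infty$ times makes the variables binary.

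Counting and sampling are the contribution of this paper. For completeness we also record what the method gives for very large $c$ (see Appendix A.2).

**Corollary 1.2.** *The program $\max\{c\cdot x: Ax=b,\ 0\le x\le u,\ x\in\mathbb Z^n\}$, with finite integer $c$ and $u$, can be solved deterministically in time $T$.*

### 1.2 Technical overview

**Maximum entropy and its failure.** Barvinok and Hartigan [BH10] count integer points using the product distribution of maximum entropy whose mean satisfies the equations. Conditioned on $Ax=b$, this distribution is exactly $\pi$. It remains to estimate the probability of $Ax=b$, which they do under hypotheses that make it approximately Gaussian.

In general this probability can be exponentially small in $n$. Take one equation in which half the coefficients are $\Delta$ and half are $\Delta+1$, with $\Delta>n$. The residue of $b$ modulo $\Delta$ dictates how many items of the second kind are used, and the maximum-entropy distribution ignores this. The hidden equation is visible at the frequency $\theta=1/\Delta$, where every product $\theta a_i$ is close to an integer.

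**Flat characters.** We call a vector of residues $\theta\cdot a_i \bmod 1$ a *character*. It is *flat* if its residues are small on almost all variables that can still change. Theorem 3.6 says, roughly, that flat characters are the only reason for a point probability to be very small.

When we find a new flat character, we *freeze* the variables on which it is large. Their values are then predictable enough for a final dynamic program. On the other variables we guess the value of the character and add it as an equation. A pigeonhole argument in $\mathbb R^m/\mathbb Z^m$ shows that there are few such steps.

**Keeping earlier guesses accurate.** Freezing variables perturbs the equations guessed earlier. Guessing all of them again after each step would cost $m^2$ bits in total.

Instead we freeze at a hierarchy of thresholds, scheduled by a binary counter as in the logarithmic method of Bentley and Saxe [BS80]. After each freeze we guess only an independent set of corrections. A second pigeonhole argument bounds their total number.

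**From the tree to an estimate.** Each leaf of the tree carries a product distribution under which the relevant event has probability at least $\exp(-\mathrm{poly}(m,\log n\Delta))$. We compute this probability from a sparse part of its Fourier transform.

Leaves may overlap, so their sum is only a crude estimate of $Z$. The random walk of Sinclair and Jerrum [SJ89] upgrades it to an approximation scheme.

### 1.3 Further related works

The closest structural ideas appear in the almost-linear-time Subset Sum algorithms of Jin and Mao [JM26] and of Chen, Mao, and Zhang [CMZ26a], and in [CMZ26b]. These papers remove exceptional items and introduce extra integer coordinates, building on the inverse theorem of Conlon, Fox, and Pham [CFP23]. The paper [CMZ26b] also measures flexibility through dual prices and branches on thin coordinates, in the tradition of Lenstra [Len83]. We use the same general plan. Their structure theorems treat the dimension as a constant, and we do not use them.

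Our Fourier estimates follow Halász [Hal77], and the pigeonhole arguments are variants of the dissociated sets used by Chang [Cha02]. Diakonikolas, Kane, and Stewart [DKS16] used sparse Fourier transforms modulo a covariance-adapted lattice for Poisson multinomial distributions. Appendix A.1 adapts that idea.

For exact counting see [Bar94, DDH+26]. Dyer [Dye03] approximately counts solutions of $m$ knapsack inequalities with arbitrarily large coefficients in $n^{O(m)}$ time.

### 1.4 Open problems

- Can the running time of Theorem 1.1 be improved to $(m\Delta)^{O(m)}$ times a polynomial?
- Our counting algorithm handles equations in binary variables. Does it extend to inequalities, or to variables with large ranges?
- Is there a deterministic approximation scheme with the same running time?

### Paper organization

Section 2 collects notation and standard facts. Section 3 gives the algorithm, assuming the probability bound proved in Section 4. Appendix A contains the remaining proofs.

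## 2 Preliminaries

### 2.1 Notations and definitions

We write $\log$ for $\log_2$, $\mathrm e(t)=e^{2\pi \mathrm i t}$, and $\|t\|$ for the distance from $t\in\mathbb R$ to $\mathbb Z$. For vectors, $u\equiv u'$ means that $u-u'$ is integral. The columns of $A$ are $a_1,\dots,a_n$, and we also call the indices *items*. A subscript $H$ restricts a vector or a matrix to the items in $H$. We omit it when the index set is clear.

**Definition 2.1 (Characters).** Let $W\in\mathbb Z^{d\times H}$, and let $\mathrm{row}(W)\subseteq\mathbb R^H$ be its real row space. A *character* of $W$ is a vector $\psi\in\mathbb Z^H+\mathrm{row}(W)$ with $\|\psi\|_\infty\le1/2$.

For parameters $G\ge\Lambda>0$, we measure residues with the function

$$\varphi_G(r)=\begin{cases}Gr^2/\Lambda&|r|\le\Lambda/G,\\ 2|r|-\Lambda/G&\text{otherwise.}\end{cases}$$

It is even, convex and 2-Lipschitz. It lies between $\min\{|r|,Gr^2/\Lambda\}$ and twice this quantity. We have $\varphi_G\ge\varphi_\Lambda$, and $\varphi_\Lambda(r)=r^2$ on $[-1,1]$. Also $\varphi_G(tr)\le t^2\varphi_G(r)$ for $t\ge1$, which with convexity gives

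$$\varphi_G(r_1+\dots+r_t)\le t\big(\varphi_G(r_1)+\dots+\varphi_G(r_t)\big).\tag{1}$$

### 2.2 Product distributions

For $p\in[0,1]^H$, let $\Pr_p$ be the law of $\xi\in\{0,1\}^H$ with independent coordinates and mean $p$. Put

$$\mathrm{kl}(y,p)=y\ln\tfrac yp+(1-y)\ln\tfrac{1-y}{1-p},\qquad \mathrm{KL}(y\|p)=\sum_i\mathrm{kl}(y_i,p_i).$$

We use the following standard estimates.

**Fact 2.2.**

1. *$\mathrm{kl}(y,p)\ge\max\{2(y-p)^2,\ (\sqrt y-\sqrt p)^2,\ y\ln(y/p)-y\}$.*
2. *If $p\le1/2$, then $\mathrm{kl}(y,p)=\Theta\big(\frac{(y-p)^2}{y+p}\ln(e+y/p)\big)$, with absolute constants.*
3. *If a distribution on $\{0,1\}^H$ has mean $y$ and is pointwise at most $e^t\Pr_p$, then $\mathrm{KL}(y\|p)\le t$.*
4. *$|1-p+p\,\mathrm e(r)|\le\exp(-8p(1-p)\|r\|^2)$. For $|r|\le1/20$, the argument of $1-p+p\,\mathrm e(r)$ is $2\pi pr+O(p|r|^3)$.*

### 2.3 Lattices

The next statement follows from Banaszczyk's transference theorem [Ban93] and John's ellipsoid theorem.

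**Fact 2.3.** *Let $\mathcal L$ be a full-rank lattice in a $t$-dimensional real vector space $S$, and let $C\subseteq S$ be an origin-symmetric convex body. If $\mathcal L+C\ne S$, then some nonzero linear functional is integral on $\mathcal L$ and at most $t^{3/2}$ on $C$.*

## 3 Algorithm for counting and sampling

Section 3.1 reduces Theorem 1.1 to a crude estimate of $Z$. Section 3.2 defines the search tree, and Section 3.3 bounds its size. Section 3.4 shows that its leaves cover at least half the weight, and Section 3.5 evaluates them.

### 3.1 A crude estimate suffices

**Lemma 3.1.** *A deterministic algorithm running in time $T$ computes $\tilde Z$ with $Z/r\le\tilde Z\le rZ$, where $r=2^{O(m\log^2m)}\Delta^{O(m)}n^{O(1)}$.*

Weights are stored in floating point, with exponents of polynomial bit length.

*Proof of Theorem 1.1 assuming Lemma 3.1.* We have $Z>0$ exactly when $\tilde Z>0$. For sampling we follow [SJ89].

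Consider the tree of prefixes $\sigma$ of solutions, and let $Z(\sigma)$ be the weight of the solutions extending $\sigma$. Give the edge above $\sigma$ the estimate of $Z(\sigma)$ from Lemma 3.1. At a full solution use its true weight, computed to high relative precision.

The edge above $\sigma$ weighs at least $Z(\sigma)/r$. This edge and all edges below it together weigh at most $nrZ(\sigma)$. Hence the lazy weighted random walk has conductance $\Omega(1/(nr^2))$. The root has stationary mass $\Omega(1/(nr^2))$. The full solutions have total mass $\Omega(1/(nr))$, distributed proportionally to $\pi$.

Started at the root, the walk therefore mixes in $\mathrm{poly}(n,r)\log(1/\varepsilon)$ steps. Repeating it until it ends at a full solution gives the sampler. Estimating successive conditional marginals from samples gives $\ln Z$ [JVV86]. ∎

### 3.2 The search tree

Let $C_0$ be a large absolute constant, and let $M$ be the least power of two that is at least $C_0(m\log(n\Delta))^2$. Set

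$$L=\log M,\quad\Lambda=M^{20},\quad P=M^{50},\quad\varepsilon_t=P^{-2t-4},\quad F=P^{2L+5},\quad N=m\Delta P^{2L+6}.$$

Then

$$m\log N\le M/4,\qquad N^{O(m)}\le2^{O(m\log^2m)}\Delta^{O(m)}n^{O(1)}.\tag{2}$$

For the second bound, note that $\log N=O(\log\Delta+L^2)$. If $\log(n\Delta)\le m^2$, then $L=O(\log m)$. Otherwise $mL^2=O(\log(n\Delta))$.

The *net* is the set of vectors in $[0,1)^m$ whose coordinates are multiples of $1/N$.

**Definition 3.2 (States).** A *state* consists of:

- a set $H\subseteq[n]$ of *active* items, and a *forecast* $g_i\in[0,1]$ for each *frozen* item $i\notin H$;
- *generators* $\psi_1,\dots,\psi_k\in\mathbb Q^H$ of the form
$$\psi_j=A^{\top}\theta_j+\sum_{j'<j}\mu_{jj'}\psi_{j'}-w_j,\qquad w_j\in\mathbb Z^H,\quad|\mu_{jj'}|\le1/2;\tag{3}$$
- for each $j$, a net point $\tilde\theta_j$ with $\|\theta_j-\tilde\theta_j\|_\infty\le1/N$, a forecast vector $g^j\in[0,1]^H$, and a value $v_j$.

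Initially $H=[n]$ and $k=0$. Vectors are restricted to $H$ whenever $H$ shrinks.

Let $W$ be the integer matrix formed by the rows of $A_H$ and $w_1,\dots,w_k$. Its row space is spanned by the rows of $A_H$ and the generators. Every $\psi\in\mathbb Z^H+\mathrm{row}(W)$ has a *normal form*

$$\psi\equiv A^{\top}\theta+\sum_j\mu_j\psi_j,\qquad\theta\in[0,1)^m,\quad\mu\in[-\tfrac12,\tfrac12)^k.\tag{4}$$

To obtain it, use (3) to remove the integer parts of $\mu_k,\dots,\mu_1$ in this order, and then reduce $\theta$ modulo $1$.

**The product distribution of a state.** Define the polytope

$$K=\big\{y\in[0,1]^H:\ \|A_Hy+A_{[n]\setminus H}\,g-b\|_\infty\le\Delta F,\ \ |\psi_j\cdot y-v_j|\le M^{-4}\text{ for all }j\big\}.$$

Fix a concave piecewise linear function $\tilde S$, with $\mathrm{poly}(n)$ rational pieces, that is within $1/(400n)$ of the binary entropy $S$ in nats. Let $z$ maximize $\sum_i(\tilde S(y_i)+c_iy_i)$ over $K$.

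Linear programming duality gives $\bar c\in c_H+\mathrm{row}(W)$ such that $z$ maximizes $\sum_i(\tilde S(y_i)+\bar c_iy_i)$ over all of $[0,1]^H$. Let $D(y)$ be the amount by which $y$ falls short of this maximum. Put

$$p_i=\frac1{1+e^{-\bar c_i}},\qquad h_i=\mathbf 1[\bar c_i>0],\qquad K_G=\{y\in K:D(y)\le G\}.$$

We have $\mathrm{kl}(y,p_i)=\ln(1+e^{\bar c_i})-S(y)-\bar c_iy$, and this function has minimum $0$. Therefore

$$|D(y)-\mathrm{KL}(y\|p)|\le1/100.\tag{5}$$

Since $\bar c-c_H\in\mathrm{row}(W)$, the ratio $\Pr_p(x)/e^{c_H\cdot x}$ depends on $x\in\{0,1\}^H$ only through $Wx$.

**Moves.** A net point $\tilde\theta$ is *coarse* if $\|\tilde\theta\cdot a_i\|>M^{-11}$ for some $i\in H$. It is *new* if it is not coarse and satisfies no relation

$$\kappa_0\tilde\theta\equiv\sum_j\kappa_j\tilde\theta_j\qquad\text{with integers }1\le\kappa_0\le M,\ |\kappa_j|\le M.\tag{6}$$

Let $\tilde w$ be a nearest integer vector to $A^{\top}\tilde\theta$. The *candidates* for $\tilde\theta$ are the vectors

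$$\psi=A^{\top}\theta+\sum_j\mu_j\psi_j-\tilde w,\qquad\theta\in\tilde\theta+[0,1/N]^m,\quad\mu\in[-\tfrac12,\tfrac12]^k.$$

The *width* of a candidate at *scale* $G$ is

$$\max_{y\in K_G}\sum_{i\in H}|y_i-h_i|\,\varphi(\psi(i)),$$

where $\varphi=\varphi_\Lambda$ if $\tilde\theta$ is coarse and $\varphi=\varphi_G$ if it is new. The scales are $\Lambda,2\Lambda,4\Lambda,\dots$, ending with the first one that is at least $2\sum_i(|\bar c_i|+1)$.

The sum above is affine in $y$, so the width can be evaluated by linear programming. It is convex and Lipschitz in $(\theta,\mu)$. We can thus minimize it within an additive $\Lambda$ in polynomial time [GLS88], using only coordinates that are multiples of $1/(2nN)$. If the candidate found has width at most $5\Lambda$, we call it a *move at scale $G$*.

**Freezing.** To freeze a *batch* $X\subseteq H$ with forecasts $g_i$, we remove $X$ from $H$ and replace each $v_j$ by

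$$v_j-\sum_{i\in X}\psi_j(i)g_i-\hat E_j.$$

The *corrections* $\hat E_j$ are zero unless they are specified below.

**Algorithm 1: one round of the search**

1. If $K=\varnothing$, abandon the state. Otherwise compute $z,p,h$, and let $g^*$ be $z$ rounded to multiples of $1/n$.
2. Look for a move at every scale and every coarse or new net point. If there is none, the state is a *leaf*. Otherwise take a move $\psi$, with net point $\tilde\theta$, at the largest possible scale.
3. If $\tilde\theta$ is coarse, freeze $\{i:|\psi(i)|>M^{-13}\}$ with forecasts $g^*$, and end the round.
4. If $\tilde\theta$ is new, freeze $\{i:|\psi(i)|>\varepsilon_0\}$ with forecasts $g^*$. Increase $k$ and append $\psi_k=\psi$, with $\tilde\theta_k=\tilde\theta$ and $g^k=g^*$. **Branch** on $v_k$, over all multiples of $M^{-9}$ within $M^{21}+1$ of $\psi_k\cdot g^k$.
5. For $t=1,2,\dots$, as long as $2^{t-1}$ divides $k$, perform a *level-$t$ freeze*:
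   - Let $X=\{i:|\psi_j(i)|>\varepsilon_t\text{ for some }j\}$. Give each $i\in X$ the forecast $g^j_i$ of the first such $j$.
   - Choose a maximal set $J\subseteq[k]$ for which every nontrivial combination $\sum_{j\in J}\kappa_j\psi_j$, with integers $|\kappa_j|\le M$, exceeds $M^{-29}\varepsilon_t$ in absolute value somewhere on $X$.
   - For each $j\in J$, **branch** on $\hat E_j$, over all multiples of $M^{-9}$ in $[-M^{22}P^2,M^{22}P^2]$.
   - For $j\notin J$, maximality gives integers $1\le\kappa_0\le M$ and $|\kappa_{j'}|\le M$ with $|\kappa_0\psi_j-\sum_{j'\in J}\kappa_{j'}\psi_{j'}|\le M^{-29}\varepsilon_t$ on $X$. Put $\hat E_j=\sum_{j'\in J}\kappa_{j'}\hat E_{j'}/\kappa_0$.
   - Freeze $X$ with these corrections.

By construction, all generators are bounded on $H$ by $\varepsilon_{t-1}$ just before a level-$t$ freeze, and by $\varepsilon_t$ just after it. At the start of every round they are bounded by $\varepsilon_1$.

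### 3.3 The size of the tree

The bounds in this subsection hold on every branch, whether or not its guesses are correct. Put $k^*=m\log N/\log M$.

**Lemma 3.3.** *A branch has at most $k^*\le M/4$ generators, at most $M/4$ coarse moves, and at most $M$ batches. All levels are at most $L$.*

*Proof.* Each $\tilde\theta_j$ was new when it was added. So the sums $\sum_j\kappa_j\tilde\theta_j$ with $\kappa_j\in\{0,\dots,M\}$ are distinct modulo $1$. This gives $(M+1)^k\le N^m$, hence $k\le k^*$.

After a coarse move with net point $\tilde\theta$, every active item satisfies

$$\|\tilde\theta\cdot a_i\|\le M^{-13}+m\Delta/N+k\varepsilon_1\le2M^{-13}.$$

Suppose there are $\lfloor m\log N\rfloor+1\le M$ coarse moves. Two subsets of their net points then have the same sum modulo $1$. So one of these net points is a signed sum of earlier ones. At the time it was used, it had $\|\tilde\theta\cdot a_i\|\le2M^{-12}$ for all active $i$. This contradicts its being coarse.

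Step 5 performs at most $2k\le M/2$ freezes in total, at levels at most $1+\log k\le L$. ∎

The next lemma is the reason for using several levels.

**Lemma 3.4.** *On each branch, the sets $J$ of Step 5 have total size at most $6k^*$.*

*Proof.* Consider all pairs $(f,j)$ where $f$ is a level freeze and $j$ lies in its set $J_f$. Let $t_f$ be the level of $f$. Split the pairs into six classes, according to $t_f\bmod3$ and the parity of the position of $f$ among the freezes of its level.

Suppose one class has more than $k^*$ pairs, and keep $\lfloor k^*\rfloor+1\le M$ of them. For each, take a normal form using only the first $j$ generators:

$$P^{t_f+2}\psi_j\equiv A^{\top}\vartheta_{f,j}+\sum_{j'\le j}\mu_{j'}\psi_{j'}.$$

By the pigeonhole principle there are integers $|\kappa_{f,j}|\le M$, not all zero, with $\sum\kappa_{f,j}\vartheta_{f,j}\equiv\delta$ and $\|\delta\|_\infty\le1/N$. Let $f$ be the last freeze with a nonzero coefficient. Let $t$ be its level and $X$ its batch. On $X$ we have

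$$\sum_{f',j}\kappa_{f',j}P^{t_{f'}+2}\psi_j\equiv A^{\top}\delta+\sum_j\nu_j\psi_j,\qquad|\nu_j|\le M^2,\tag{7}$$

and only generators created before $f$ occur.

We claim that $|P^{t'+2}\psi_j|\le P^{-t-3}$ on $X$ for every term from an earlier freeze $f'$, of level $t'$. There are three cases.

- If $t'\ge t+3$, then $|\psi_j|\le\varepsilon_{t'}$ since the time of $f'$. The term is at most $P^{-t'-2}$.
- If $t'\le t-3$, we use $|\psi_j|\le\varepsilon_{t-1}$. The term is at most $P^{t'-2t}$.
- If $t'=t$, the two positions differ by at least two, so a level-$(t+1)$ freeze occurred in between. Hence $|\psi_j|\le\varepsilon_{t+1}$, and the term is at most $P^{-t-4}$.

On the right side of (7), each generator is at most $\varepsilon_{t-1}\le P^{-t-3}$, and $|\delta\cdot a_i|\le P^{-2L-6}$.

Let $u=P^{t+2}\sum_{j\in J_f}\kappa_{f,j}\psi_j$ be the contribution of $f$. We have shown that $u$ is within $M^4P^{-t-3}$ of an integer vector on $X$. Also $|u|\le M^2P^{t+2}\varepsilon_{t-1}<1/4$. Therefore

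$$|u|\le M^4P^{-t-3}<P^{t+2}\cdot M^{-29}\varepsilon_t\quad\text{on }X,$$

which contradicts the choice of $J_f$. ∎

**Corollary 3.5.** *The tree has $N^{O(m)}$ nodes and can be constructed in time $T$.*

*Proof.* A branch makes at most $7k^*$ guesses, each with at most $P^3=M^{150}$ options. Trying all net points and all integer relations takes $N^m(2M+1)^{k+1}=N^{O(m)}$ steps, times a polynomial.

The generators have denominators dividing $(2nN)^k$, and all forecasts are multiples of $1/n$. Thus all linear programs have polynomial bit length. Now apply (2). ∎

### 3.4 The leaves cover the solutions

We first state our main probabilistic tool, which is proved in Section 4.

**Theorem 3.6 (Point probabilities).** *Let $\ell$ be an integer larger than a suitable absolute constant, and let $G\ge\Lambda=\ell^{10}$. Let $W\in\mathbb Z^{d\times H}$ have columns $W_i$, and suppose $q^d\le2^\ell$ for $q=|H|+1+2\sum_i\|W_i\|_1$. Let $p\in(0,1)^H$ and $h,x\in\{0,1\}^H$, with $|p_i-h_i|\le1/2$ for all $i$.*

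*Let $\mathcal Y\subseteq[0,1]^H$ be convex, with $\mathrm{KL}(y\|p)\le2G$ for all $y\in\mathcal Y$ and $\mathrm{KL}(z\|p)\le1/100$ for some $z\in\mathcal Y$. Call a character $\psi$ of $W$ **$\varphi$-flat** if $\sum_i|y_i-h_i|\varphi(\psi(i))\le\Lambda$ for all $y\in\mathcal Y$. Assume:*

- *(a) Every $\varphi_\Lambda$-flat character has $\|\psi\|_\infty\le\ell^{-5}$.*
- *(b) Every $\varphi_G$-flat character lies in $\mathrm{row}(W)$ and has $|\psi\cdot(y-x)|\le1/4$ for all $y\in\mathcal Y$.*

*Then $\Pr_p[W\xi=Wx]\ge e^{-G/4}$.*

In our states, $W$ has at most $M/2$ rows and entries of magnitude at most $m\Delta+1$. So $q\le2^M$, and we may take $\ell=M^2$.

**Lemma 3.7.** *If a state has no move at scale $G$, then $\Pr_p[W\xi=Wx]\ge e^{-G/4}$ for every $x\in K\cap\{0,1\}^H$.*

*Proof.* We apply Theorem 3.6 with $\mathcal Y=K_G$. The divergence bounds follow from (5).

Let $\psi$ be a character with normal form $(\theta,\mu)$. Round $\theta$ down to a net point $\tilde\theta$. The candidate $\psi'$ with parameters $(\theta,\mu)$ satisfies $\psi'\equiv\psi$ and $\|\psi'\|_\infty\le5/8$. Hence $|\psi'(i)|\le2|\psi(i)|$ for all $i$. So if $\psi$ is flat for the function used at $\tilde\theta$, then $\psi'$ has width at most $4\Lambda$, and a move would have been found.

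If $\psi$ is $\varphi_\Lambda$-flat, it follows that $\tilde\theta$ is not coarse. Then $\|\psi\|_\infty\le M^{-11}+m\Delta/N+k\varepsilon_1\le M^{-10}$, which proves (a).

If $\psi$ is $\varphi_G$-flat, it is also $\varphi_\Lambda$-flat, so $\tilde\theta$ is neither coarse nor new. Combining a relation (6) with (3) and (4) gives

$$\kappa_0\psi\equiv\sum_j\nu_j\psi_j+A^{\top}\delta,\qquad|\nu_j|\le M^2,\quad\|\delta\|_\infty\le M^2/N.$$

Both sides have maximum norm less than $1/2$, so they are equal. Thus $\psi\in\mathrm{row}(W)$. For $x,y\in K$ we obtain

$$|\psi\cdot(y-x)|\le kM^2\cdot2M^{-4}+m\,(M^2/N)\cdot2\Delta F\le1/4,$$

which proves (b). ∎

Let $\lfloor g\rceil$ denote the forecasts rounded to $\{0,1\}$. A leaf *covers* a solution $x$ if all of the following hold:

- $x_H\in K$;
- the frozen part of $x$ is within Hamming distance $2F^2$ of $\lfloor g\rceil$;
- $\Pr_p[W\xi=Wx_H]\ge e^{-\Lambda/4}$.

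**Lemma 3.8.** *Suppose $Z>0$. The solutions covered by no leaf have total weight less than $Z/2$.*

*Proof.* Let $\mathcal X$ be any set of solutions of weight at least $Z/2$. We follow one branch, shrinking $\mathcal X$ along the way, and find a covered member.

Whenever a batch $X$ is frozen, we replace $\mathcal X$ by its heaviest part on which $W_Xx_X$ is constant. Whenever a row $w_k$ is appended, we do the same for $w_k\cdot x_H$. Thus $Wx_H$ is always constant on $\mathcal X$.

Call a set of solutions *large* if its weight is at least $e^{-M^3}Z$. There are at most $M$ batches, each with at most $2^{M^2/2}$ parts, and at most $M/4$ rows, each with at most $2^M$ parts. So $\mathcal X$ always remains large.

For a large subset of the current $\mathcal X$, write $\bar x$ for its weighted mean. We maintain the following invariants for every such $\bar x$.

- **(I1)** For each generator, $\sum_{i\in H}|\psi_j(i)|\,|\bar x_i-g^j_i|\le M^{21}$.
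- **(I2)** For each batch $X$, the sum $\sum_{i\in X}|\bar x_i-g_i|$ is at most $P$ if $X$ came from Step 3. It is at most $M^{22}/\varepsilon_t$ if $X$ was frozen at threshold $\varepsilon_t$, $t\ge0$.
- **(I3)** $|\psi_j\cdot x_H-v_j|\le M^{-4}$ for all $j$ and all $x\in\mathcal X$.

By (I2), the mean of $\mathcal X$ is within $\ell_1$-distance $F$ of $g$ on the frozen items. The frozen sum $s=A_{[n]\setminus H}\,x_{[n]\setminus H}$ is constant on $\mathcal X$, so it equals its value at the mean. Together with (I3), this shows that the set

$$\mathcal C=\{\xi\in\{0,1\}^H:W\xi=Wx_H\}\qquad(x\in\mathcal X)$$

is contained in $K$.

*The mean lies in $K_G$.* Suppose a round takes a move at scale $G$. Then $\Pr_p(\mathcal C)\ge e^{-G/2}$. If $G$ is the last scale, this holds because every single point has at least this probability. Otherwise it follows from Lemma 3.7 at scale $2G$.

Any frozen assignment with sum $s$, combined with any member of $\mathcal C$, is a solution. So $Z$ is at least the product of the total weights of these two families. It follows that, in a large subset of $\mathcal X$, the law of $x_H$ is pointwise at most

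$$e^{M^3}\,\frac{\Pr_p(\cdot)}{\Pr_p(\mathcal C)}.$$

Here we used that $\Pr_p$ is proportional to the weight on $\mathcal C$. By Fact 2.2(3) and (5), $D(\bar x_H)\le M^3+G/2+1\le G$. Hence $\bar x_H\in K_G$.

*Invariants (I1) and (I2).* Let $\psi$ be the chosen move, and put $\gamma_i=|\bar x_i-h_i|+|z_i-h_i|$. Since $\bar x_H,z\in K_G$, we have $\sum_i\gamma_i\varphi(\psi(i))\le10\Lambda$.

For a coarse move, this gives $\sum_{i\in X}|\bar x_i-g^*_i|\le10\Lambda M^{26}+1\le P$.

For a new move, complement the coordinates with $h_i=1$. Use the inequality $(y-y')^2/(y+y')\le2(\sqrt y-\sqrt{y'})^2$ and Fact 2.2(1) to get

$$\sum_i(\bar x_i-z_i)^2/\gamma_i\le4\,\mathrm{KL}(\bar x_H\|p)+4\,\mathrm{KL}(z\|p)\le5G.$$

We now bound $\sum_i|\psi(i)|\,|\bar x_i-z_i|$. The items with $|\psi(i)|>\Lambda/G$ contribute at most $10\Lambda$. By Cauchy–Schwarz, the others contribute at most $\sqrt{5G\cdot10\Lambda^2/G}\le8\Lambda$.

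This proves (I1) for the new generator. For the batches of Steps 4 and 5, (I2) follows by summing (I1) over the generators. Both invariants persist when $H$ and $\mathcal X$ shrink.

*Invariant (I3).* The value $\psi_k\cdot x_H$ is constant on $\mathcal X$. By (I1), some branch of Step 4 has $v_k$ within $M^{-9}$ of it.

When a batch $X$ is frozen, the ideal correction is

$$E_j=\sum_{i\in X}\psi_j(i)(x_i-g_i).$$

It is constant on the new $\mathcal X$, so we may evaluate it at the mean and apply (I2).

In Steps 3 and 4, the existing generators are at most $\varepsilon_1$. Hence $|E_j|\le\varepsilon_1M^{22}/\varepsilon_0\le M^{-6}$, and $\hat E_j=0$ is accurate enough.

In Step 5 we have $|E_j|\le\varepsilon_{t-1}M^{22}/\varepsilon_t=M^{22}P^2$. We follow a branch with $|\hat E_j-E_j|\le M^{-9}$ for all $j\in J$. For $j\notin J$ the error is then at most

$$kM\cdot M^{-9}+M^{-29}\varepsilon_t\cdot M^{22}/\varepsilon_t\le M^{-6}.$$

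There are at most $M$ batches, so (I3) holds throughout.

*The leaf.* The branch is never abandoned, because $\mathcal C\subseteq K$. By Lemma 3.3 it reaches a leaf, and there Lemma 3.7 gives $\Pr_p(\mathcal C)\ge e^{-\Lambda/4}$.

Every move has $\sum_i\psi(i)^2\min\{g_i^*,1-g_i^*\}\le5\Lambda+1$, since $z\in K_G$. Summing over the batches gives

$$\|g-\lfloor g\rceil\|_1\le M\cdot M^{22}/\varepsilon_L^2\le F^2.$$

So the average Hamming distance from the frozen part of a member of $\mathcal X$ to $\lfloor g\rceil$ is at most $F+F^2$. Some member of $\mathcal X$ is therefore covered. ∎

### 3.5 Evaluating the leaves

The following lemma is proved in Appendix A.1.

**Lemma 3.9.** *Given a leaf and an integer vector $\beta$, we can compute $\Pr_p[W\xi=\beta]$ within $\pm e^{-\Lambda}$ in time $T$.*

*Proof of Lemma 3.1.* For each leaf, enumerate the integer vectors $s$ with $\|s-A_{[n]\setminus H}\,g\|_\infty\le\Delta F$.

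Let $\Phi(s)$ be the total weight of the frozen assignments that have sum $s$ and are within Hamming distance $2F^2$ of $\lfloor g\rceil$. We compute these numbers by dynamic programming over the frozen items. The program records the number of changes to $\lfloor g\rceil$ and their vector sum, so it has $N^{O(m)}$ states.

For binary $x_H\in K$ with $A_Hx_H=b-s$, the vector $Wx_H$ is determined by $s$. Indeed, by (3), $\psi_j\cdot x_H$ is determined modulo $1$ by $b-s$ and the earlier values $\psi_{j'}\cdot x_H$. It must also be within $M^{-4}$ of $v_j$. Let $\beta(s)$ be the resulting vector. We skip $s$ if there is none.

The active assignments with $Wx_H=\beta(s)$ have total weight $\Gamma(s)\Pr_p[W\xi=\beta(s)]$. Here

$$\Gamma(s)=e^{(c_H-\bar c)\cdot x_H}\prod_{i\in H}(1+e^{\bar c_i}),$$

which is computable from $\beta(s)$. Let $\hat p(s)$ be the estimate from Lemma 3.9, and output

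$$\tilde Z=\sum_{\text{leaves}}\ \sum_s\Phi(s)\,\Gamma(s)\max\{\hat p(s)-e^{-\Lambda},0\}.$$

Each term is at most the weight of a set of solutions. Hence $\tilde Z\le N^{O(m)}Z$.

If the leaf covers a solution with frozen sum $s$, the corresponding term is at least half the weight of that set. Lemma 3.8 then gives $\tilde Z\ge Z/4$.

Evaluating the nonnegative sums and products in floating point costs at most another factor of two. The lemma follows from (2) and Corollary 3.5. ∎

## 4 A lower bound on point probabilities

In this section we prove Theorem 3.6. We construct a product distribution close to $\Pr_p$ under which all large Fourier coefficients have the right phase. We then transfer the resulting bound back to $\Pr_p$.

Complementing a coordinate negates its column and the corresponding entry of each character. We may therefore assume $h=0$ and $p_i\le1/2$. Let $\alpha\le1/50$ be a small absolute constant, fixed at the end, and let $\ell$ be large in terms of $\alpha$.

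### 4.1 One point that detects all flat characters

**Lemma 4.1.** *There is $\bar y\in\mathcal Y$ with the following property, for both $\varphi\in\{\varphi_\Lambda,\varphi_G\}$. Every character with $\sum_i\bar y_i\varphi(\psi(i))\le\Lambda/(12\ell^3)$ is $\varphi$-flat.*

*Proof.* Fix $\varphi$. For as long as possible, choose characters $\psi^s$ and points $y^s\in\mathcal Y$ such that

$$\sum_iy^s_i\varphi(\psi^s(i))>\Lambda,\qquad\sum_iy^{s'}_i\varphi(\psi^s(i))\le\frac{\Lambda}{4\ell^2}\quad\text{for all }s'<s.$$

Suppose this lasts $\ell+1$ steps. Write $\psi^s\equiv W^{\top}\theta^s$. Since $2^{\ell+1}>q^d$, two subset sums of the $\theta^s$ lie in the same cube of side $1/q$ modulo $1$. So a nontrivial combination of the $\psi^s$, with coefficients in $\{0,\pm1\}$, is congruent to a vector $\rho$ with $\|\rho\|_1\le1/2$.

Let $s$ be the first index with a nonzero coefficient. Then $|\psi^s(i)|\le|\rho_i|+\sum_{s'>s}|\psi^{s'}(i)|$. By (1),

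$$\sum_iy^s_i\varphi(\psi^s(i))\le(\ell+1)\Big(1+\ell\cdot\frac\Lambda{4\ell^2}\Big)\le\Lambda,$$

a contradiction. So the process stops within $\ell$ steps.

Let $\bar y$ be the average of $z$ and the at most $2\ell$ points chosen for the two functions. A non-flat character below the stated bound would extend one of the two processes. ∎

Put $y^0=(1-\alpha)z+\alpha\bar y\in\mathcal Y$. By convexity, $\mathrm{KL}(y^0\|p)\le3\alpha G$. Fact 2.2(1) gives $z_i\le0.58$, so $y^0_i\le0.6$.

Let $\tau=\alpha G/\ell$, and call item $i$ *expensive* if $p_i<e^{-\tau}$. For an expensive item, either $y^0_i\le e\sqrt{p_i}\le1/|H|$, or $\mathrm{kl}(y^0_i,p_i)\ge y^0_i\tau/2$. Hence the expensive items have total $y^0$-mass at most $1+6\ell\le7\ell$.

Obtain $y^1$ from $y^0$ by setting the expensive coordinates to zero. Then

$$\|y^1-y^0\|_1\le7\ell,\qquad\mathrm{KL}(y^1\|p)\le4\alpha G.\tag{8}$$

Both functions $\varphi$ are at most $1$ on $[-1/2,1/2]$. So Lemma 4.1 shows, for every character $\psi$,

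$$\sum_iy^1_i\varphi(\psi(i))\le\ell^6\quad\Longrightarrow\quad\psi\text{ is }\varphi\text{-flat}.\tag{9}$$

### 4.2 Aligning the phases

For $\theta\in\mathbb R^d$, let $\psi_\theta\equiv W^{\top}\theta$ have entries in $(-1/2,1/2]$, and put $w_\theta=W^{\top}\theta-\psi_\theta\in\mathbb Z^H$. Define

$$\mathcal B=\Big\{\theta:\sum_iy^1_i\psi_\theta(i)^2\le2\ell\Big\}.$$

By (9) and assumption (a), $\|\psi_\theta\|_\infty\le\ell^{-5}$ for all $\theta\in\mathcal B$.

We will perturb $y^1$ within

$$B=\Big\{u:\ |u_i|\le y^1_i/2\text{ for all }i,\ \ \sum_{i:\,y^1_i>0}u_i^2/y^1_i\le\alpha G\Big\}.$$

**Lemma 4.2.** *There is $y\in y^1+B$ such that $\|\theta\cdot Wx-\psi_\theta\cdot y\|\le1/\ell$ for all $\theta\in\mathcal B$.*

*Proof.* Let $U=B+\{u':\|u'\|_1\le\ell^4\}$. This is a symmetric convex body. Write $\|\psi\|_*=\max_{u\in U}\psi\cdot u$.

*Step 1: a vector $\psi\in\mathbb Z^H+\mathrm{row}(W)$ with $\|\psi\|_*\le\ell^3$ is a $\varphi_G$-flat character.* We have $\|\psi\|_\infty\le1/\ell$, so $\psi$ is a character. Put

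$$\sigma=\sum_iy^1_i\min\{|\psi(i)|,\,G\psi(i)^2/\Lambda\},\qquad u_i=t\,y^1_i\,\mathrm{sgn}(\psi(i))\min\{1,\,G|\psi(i)|/\Lambda\}.$$

Then $\psi\cdot u=t\sigma$ and $\sum_iu_i^2/y^1_i\le t^2G\sigma/\Lambda$. Thus $u\in B$ whenever $0\le t\le1/2$ and $t^2\sigma\le\alpha\Lambda$.

If $\sigma>\alpha\Lambda$, the choice $t=\frac12\sqrt{\alpha\Lambda/\sigma}$ gives $\psi\cdot u\ge\alpha\Lambda/2>\ell^3$, which is impossible. So we may take $t=1/2$, and we get $\sigma\le2\ell^3$. Now (9) applies.

*Step 2: some $u^{(1)}\in U/2$ has $W(y^1+u^{(1)})=Wx$.* Otherwise, separation gives $\psi\in\mathrm{row}(W)$ with $\|\psi\|_*=1$ and $\psi\cdot(x-y^1)>1/2$. By Step 1, assumption (b) and (8),

$$|\psi\cdot(x-y^1)|\le1/4+7\ell\cdot\ell^{-4}<1/2,$$

a contradiction.

*Step 3: a few integer vectors generate all the $w_\theta$.* Choose a maximal list $\theta^1,\dots,\theta^t\in\mathcal B$ such that no nontrivial $\{0,\pm1\}$-combination is within $\ell_\infty$-distance $1/q$ of $\mathbb Z^d$. The pigeonhole principle gives $t\le\ell$.

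By maximality, each $\theta\in\mathcal B$ can be written as $\sum_s\epsilon_s\theta^s+\kappa+\delta$, with $\epsilon_s\in\{0,\pm1\}$, $\kappa\in\mathbb Z^d$ and $\|\delta\|_\infty\le1/q$. Then

$$w_\theta=\sum_s\epsilon_sw_{\theta^s}+W^{\top}\kappa.\tag{10}$$

Indeed, the difference of the two sides is an integer vector of maximum norm at most $(\ell+1)\ell^{-5}+1/2<1$.

*Step 4: these vectors can be given integer values.* Define $\Pi(u)=(w_{\theta^s}\cdot u)_{s\le t}$. Let

$$S=\Pi(\ker W),\qquad\mathcal L=S\cap\mathbb Z^t,\qquad C=\Pi\big((U/2)\cap\ker W\big).$$

The subspace $S$ is rational, so $\mathcal L$ has full rank in it. We claim that $\mathcal L+C=S$.

If not, Fact 2.3 gives a nonzero functional on $S$ that is integral on $\mathcal L$ and at most $\ell^{3/2}$ on $C$. Since $\mathcal L$ is primitive in $\mathbb Z^t$, this functional is the restriction of an integer vector. We thus obtain an integer combination $w$ of the $w_{\theta^s}$ that does not vanish on $\ker W$ and is at most $2\ell^{3/2}$ on $U\cap\ker W$.

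By the Hahn–Banach theorem, some $\psi\in w+\mathrm{row}(W)$ has $\|\psi\|_*\le2\ell^{3/2}$. Step 1 and assumption (b) give $\psi\in\mathrm{row}(W)$. Then $w$ vanishes on $\ker W$, a contradiction.

By Step 2, $\Pi(y^1+u^{(1)})\in\Pi(x)+S$, and $\Pi(x)$ is integral. The claim therefore yields $u^{(2)}\in(U/2)\cap\ker W$ such that $y^*=y^1+u^{(1)}+u^{(2)}$ has $Wy^*=Wx$ and $\Pi(y^*)\in\mathbb Z^t$.

Finally, write $y^*=y+u'$ with $y\in y^1+B$ and $\|u'\|_1\le\ell^4$. For $\theta\in\mathcal B$, equation (10) shows that $w_\theta\cdot y^*$ is an integer. Hence

$$\theta\cdot Wx=(w_\theta+\psi_\theta)\cdot y^*\equiv\psi_\theta\cdot y+\psi_\theta\cdot u',$$

and $|\psi_\theta\cdot u'|\le1/\ell$. ∎

### 4.3 Fourier inversion and change of measure

*Proof of Theorem 3.6.* Take $y$ from Lemma 4.2, and let $\mathcal E$ be the event $W\xi=Wx$. By the choice of $q$, this event is the same as congruence modulo $q$. So

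$$\Pr_y(\mathcal E)=q^{-d}\sum_{\theta\in\{0,\frac1q,\dots,\frac{q-1}q\}^d}\mathrm e(-\theta\cdot Wx)\prod_i\big(1-y_i+y_i\,\mathrm e(\psi_\theta(i))\big).$$

We have $y^1_i/2\le y_i\le0.9$, so $y_i(1-y_i)\ge y^1_i/20$. By Fact 2.2(4), each term with $\theta\notin\mathcal B$ has modulus at most $e^{-0.8\ell}$. These terms total at most $2^\ell e^{-0.8\ell}\le1/2$.

For $\theta\in\mathcal B$, Fact 2.2(4) and Lemma 4.2 show that the argument of the term, modulo $2\pi$, is

$$O(1/\ell)+O\Big(\sum_iy_i|\psi_\theta(i)|^3\Big)=O(1/\ell).$$

Its real part is therefore nonnegative. The term $\theta=0$ equals $1$. Thus

$$\Pr_y(\mathcal E)\ge2^{-\ell-1}.\tag{11}$$

Next we bound the divergence of $y=y^1+u$. Fact 2.2(2) gives

$$\mathrm{kl}(y_i,p_i)=O\big(\mathrm{kl}(y^1_i,p_i)+u_i^2/y^1_i\big).$$

To check this, note that the logarithmic factor is bounded when $y^1_i\le2p_i$, and that $|u_i|\le y_i^1-p_i$ otherwise. By (8) and the definition of $B$, we get $\mathrm{KL}(y\|p)=O(\alpha G)$.

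Let $R=\Pr_y/\Pr_p=\prod_iR_i$ be the likelihood ratio, and put $s=1/\tau\le1$. Since $y$ vanishes on the expensive items, every factor satisfies $R_i\le e^\tau$. Comparing second derivatives gives, for $0\le t\le e^\tau$,

$$t^{1+s}-1-(1+s)(t-1)\le2es\,(t\ln t-t+1).$$

Take expectations at $t=R_i$ and multiply over $i$. This yields $\ln\mathbb E_p[R^{1+s}]\le2es\,\mathrm{KL}(y\|p)$.

Hölder's inequality states that

$$\Pr_y(\mathcal E)\le\mathbb E_p[R^{1+s}]^{1/(1+s)}\cdot\Pr_p(\mathcal E)^{s/(1+s)}.$$

With (11), we conclude that

$$\ln\frac1{\Pr_p(\mathcal E)}\le(1+\tau)(\ell+1)+2e\,\mathrm{KL}(y\|p)=O(\alpha G).$$

The implied constant is absolute. Choosing $\alpha$ small enough makes the right side at most $G/4$. ∎

## A Omitted proofs

### A.1 Proof of Lemma 3.9

Replace each $p_i$ by a rational within $e^{-3\Lambda}/n$ of it. This changes any probability by at most $e^{-3\Lambda}$.

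Let $d=m+k$ and $V_i=(a_i,\psi_1(i),\dots,\psi_k(i))$. By (3), the map $W_i\mapsto V_i$ comes from a triangular linear map with diagonal entries $\pm1$. Let $\mathcal Z$ be the image of $\mathbb Z^d$ under this map, and let $v$ be the image of $\beta$. We need the probability that $Y=\sum_i\xi_iV_i$ equals $v$.

**Reducing modulo a lattice.** Let $E$ be diagonal, with its first $m$ entries equal to $M\Delta$ and the others equal to $M$. Put

$$\Sigma=E^2+\sum_ip_i(1-p_i)V_iV_i^{\top}.$$

Measure lengths by $|u|^2=u^{\top}\Sigma^{-1}u$. Then $|V_i|\le1$. Rounding one coordinate at a time moves any point into $\mathcal Z$ by a distance of at most $1$.

Along any unit direction, $Y-\mathbb EY$ is a sum of independent centered terms. They are bounded by $1$ and have total variance at most $1$. So this component exceeds $3\Lambda$ in absolute value with probability at most $2e^{1-3\Lambda}$. Hence

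$$|Y-\mathbb EY|\le3\sqrt d\,\Lambda$$

except with probability $e^{-2\Lambda}$. If $|v-\mathbb EY|$ exceeds this bound, we output $0$.

Otherwise, take a rational basis that is orthogonal for this inner product and has lengths in $[M\Lambda,2M\Lambda]$. Round its vectors to $b_1,\dots,b_d\in\mathcal Z$. They generate a lattice $\mathcal L$ whose nonzero vectors have length at least $M\Lambda-\sqrt d>6\sqrt d\,\Lambda$. Therefore $\Pr[Y=v]$ is within $e^{-2\Lambda}$ of

$$\Pr[Y\in v+\mathcal L]=\frac1{[\mathcal Z:\mathcal L]}\sum_{\omega\in\mathcal L^*/\mathcal Z^*}\mathrm e(-\omega\cdot v)\prod_i\big(1-p_i+p_i\,\mathrm e(\omega\cdot V_i)\big).\tag{12}$$

**Listing the significant frequencies.** Call $\omega$ *significant* if $\sum_ip_i(1-p_i)\|\omega\cdot V_i\|^2\le\Lambda$. By Fact 2.2(4), omitting any set of other terms changes (12) by at most $e^{-8\Lambda}$.

As in (4), each class modulo $\mathcal Z^*$ has a unique representative $\omega=(\theta,\mu)\in[0,1)^m\times[-\frac12,\frac12)^k$. Fix a net point $\tilde\theta$, with its vector $\tilde w$, and consider the representatives with $\theta\in\tilde\theta+[0,1/N)^m$.

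As in the proof of Lemma 3.7, $|\omega\cdot V_i-\tilde w_i|\le2\|\omega\cdot V_i\|$. So each significant $\omega$ among them satisfies

$$Q(\omega):=\sum_ip_i(1-p_i)(\omega\cdot V_i-\tilde w_i)^2+\big\|E\big(\omega-(\tilde\theta,0)\big)\big\|_2^2\le5\Lambda.$$

The function $Q$ is nonnegative, and its quadratic part is $\Sigma$. If $\omega_0$ is its minimizer, then $(\omega-\omega_0)^{\top}\Sigma(\omega-\omega_0)\le5\Lambda$. Thus each integer $\omega\cdot b_r$ lies within $3M\Lambda\sqrt{5\Lambda}$ of $\omega_0\cdot b_r$.

These $d$ integers determine $\omega$. We enumerate the at most $\Lambda^{2d}=N^{O(m)}$ possibilities and keep the representatives that belong to $\tilde\theta$.

Doing this for every net point lists each significant class exactly once. We evaluate the listed terms of (12) to polynomially many bits. The total error is below $e^{-\Lambda}$, and the time is $T$. ∎

### A.2 Proof of Corollary 1.2

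Solve the linear relaxation. If the integer program is feasible, some optimal solution is within $\ell_1$-distance $m(2m\Delta+1)^m$ of an optimal vertex [EW20]. Restrict each variable to the resulting range. Write it as its new lower bound plus a sum of binary variables. This gives a 0-1 program with $n'=n(m\Delta)^{O(m)}$ variables.

Multiply the integer vector $c$ by an integer $t>2(n'+\ln r)$, where $r$ is the ratio in Lemma 3.1 for this program. If $\tilde Z=0$, the program is infeasible. Otherwise $|\ln\tilde Z-t\cdot\mathrm{OPT}|\le n'\ln2+\ln r<t/2$, which determines $\mathrm{OPT}$. Fixing the variables one at a time recovers an optimal solution. ∎
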